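\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZO}{\{0,1\}}
\newcommand{\Search}{\mathrm{Search}}
\newcommand{\Hinf}{\mathbf{H}_{\infty}}
\newcommand{\Dinf}{\mathbf{D}_{\infty}}
\DeclareMathOperator{\Exp}{\mathbb{E}}

\title{Searching for a Falsified Clause in Random $(\log n)$-CNFs\\
is Hard for Linear-Time Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every constant $k$, a branching program that makes at most $kn$ queries needs size $2^{\Omega(n)}$ to find a falsified clause of a random unsatisfiable $O(\log n)$-CNF over $n$ variables. In particular, this search problem is hard for read-twice programs. The proof also gives an explicit Boolean function with the time--space trade-off $T=\Omega(n\log(n/S)/\log\log(n/S))$, which squares the superlinear factor in the bound of Beame, Saks, Sun and Vee.
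\end{abstract}

\section{Introduction}

Our subject is the time and memory needed to locate a clause that a given assignment falsifies.

\begin{definition}[\cite{LNNW95}]
For an unsatisfiable CNF $\varphi=C_1\wedge\dots\wedge C_m$ in $n$ variables, the \emph{falsified clause search problem} $\Search_\varphi$ is the following task.
\begin{itemize}[itemindent=1cm,itemsep=0cm,topsep=0.1cm]
\item[\textit{input:}] an assignment $x\in\ZO^n$;
\item[\textit{output:}] an index $i\in[m]$ with $C_i(x)=0$.
\end{itemize}
\end{definition}

A \emph{branching program} is a directed acyclic graph with one source. Each inner node queries a variable and has one outgoing edge per answer, and each sink carries an output. The \emph{size} is the number of nodes, the \emph{space} $S$ is the logarithm of the size, and the \emph{time} $T$ is the largest number of queries made on any input. Two lines of research lead to the question of how large a program for $\Search_\varphi$ must be.

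\paragraph{Proof complexity.}
Read-once programs for $\Search_\varphi$ are equivalent to regular Resolution refutations of $\varphi$~\cite{LNNW95}, so many lower bounds are known for them. An unrestricted program can test the clauses one after another, and then its size is linear in the size of $\varphi$. Two standard restrictions lie between these extremes. A \emph{read-$k$} program queries each variable at most $k$ times. A \emph{$(1,+\ell)$}-program queries at most $\ell$ variables more than once. We impose these conditions only on paths that some input follows, which makes the lower bounds stronger.

A few repetitions already give short refutations of formulas that are hard for Resolution~\cite{Knop17}. Sofronova and Sokolov~\cite{SS21} proved the first exponential lower bound for $(1,+\ell)$-programs solving $\Search_\varphi$. They use flow formulas, and $\ell$ is at most logarithmic. They left open the cases of read-twice programs and of $\ell=n^{\varepsilon}$. To our knowledge, no superpolynomial bound was known in either case for any CNF.

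\paragraph{Time--space trade-offs.}
Much more is known for decision problems. After the work of Borodin, Razborov and Smolensky~\cite{BRS93} and of Beame, Jayram and Saks~\cite{BJS01}, Ajtai~\cite{Ajtai02,Ajtai05} proved exponential size bounds for programs running in any linear time. Beame, Saks, Sun and Vee~\cite{BSSV03} improved this to
\begin{equation}\label{eq:bssv}
T=\Omega\left(n\sqrt{\log(n/S)/\log\log(n/S)}\right)
\end{equation}
for an explicit Boolean function and for element distinctness. These are the best bounds we know of for either task on general branching programs.

All these proofs find a large rectangle on which the program is constant, and then show that the function has no such rectangle. This plan fails for $\Search_\varphi$. The assignments that falsify a clause form a huge subcube, and one output is correct on all of it.

\subsection{Random CNF}

The hard formulas come from the usual model.

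\begin{definition}
A formula $\bm\varphi\sim\mathfrak F(m,n,\Delta)$ consists of $m$ independent clauses. Each has $\Delta$ distinct variables, chosen uniformly from $n$ variables, with uniformly random signs.
\end{definition}

If $m\ge n2^\Delta$, then $\bm\varphi$ is satisfiable with probability at most $2^n(1-2^{-\Delta})^m\le(2/e)^n$. Such formulas have been a benchmark for proof systems since the Resolution lower bound of Chv\'atal and Szemer\'edi~\cite{CS88}. Our main theorem shows that fast programs of subexponential size fail on them for almost all inputs.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that the following holds. Let $k\ge2$ be an integer, which may depend on $n\ge4$. Let $k^{ck}\log n\le\Delta\le n$ and $m\le n^22^\Delta$. With probability at least $1-e^{-n}$ over $\bm\varphi\sim\mathfrak F(m,n,\Delta)$, every branching program of time at most $kn$ and size at most $2^{n/k^{ck}}$ outputs a falsified clause on at most a $2^{-\Delta/k^{ck}}$ fraction of the assignments.
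\end{theorem}

For constant $k$ and $\Delta=\lceil k^{ck}\log n\rceil$, the formula has polynomial size and the bound is $2^{\Omega(n)}$. This is optimal up to the constant in the exponent. By averaging, the theorem also applies to randomized programs, that is, to distributions over programs obeying the same bounds. The proof answers both questions of~\cite{SS21}, with a linear number of repeated variables.

\begin{corollary}\label{cor:repeat}
There are constants $C,\varepsilon>0$ such that, for $\Delta=\lceil C\log n\rceil$ and $m=n2^\Delta$, whp $\bm\varphi\sim\mathfrak F(m,n,\Delta)$ is unsatisfiable and every read-twice program and every $(1,+\varepsilon n)$-program for $\Search_{\bm\varphi}$ has size at least $2^{\varepsilon n}$.
\end{corollary}

We prove nothing for formulas of constant width. There Theorem~\ref{thm:main} cannot hold as stated, since a fixed clause is falsified by a constant fraction of the assignments.

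\subsection{Explicit Functions}

The structural lemma behind Theorem~\ref{thm:main} also improves~\eqref{eq:bssv}. In the next two statements $S\ge1$, and $n/S$ exceeds a large absolute constant.

\begin{theorem}\label{thm:explicit}
There is a polynomial-time computable family $f_n\colon\ZO^n\to\ZO$ such that every branching program of time $T$ and space $S$ that agrees with $f_n$ on at least $2/3$ of the inputs satisfies
\[
T=\Omega\left(n\cdot\frac{\log(n/S)}{\log\log(n/S)}\right).
\]
\end{theorem}

\begin{theorem}\label{thm:ed}
The same trade-off holds for deterministic $n^2$-way branching programs that decide whether $x_1,\dots,x_n\in[n^2]$ are pairwise distinct.
\end{theorem}

\subsection{Prior Results and Technique}

Our starting point is the result of Riazanov, Sofronova, Sokolov and Yuan~\cite{RSSY25} that $\Search_{\bm\varphi}$ needs $\Omega(n)$ bits of randomized communication for a random $O(\log n)$-CNF. As in the Cutting Planes bounds of~\cite{HP17,FPPR22,Sok24}, they split the variables between two players. Working with uniform inputs, they use the method of~\cite{GPW20,GGJL25} to keep both sides of every rectangle pseudorandom. Their key observation is that a typical clause has logarithmically many variables on \emph{each} side. So if one player has arranged to falsify her half of a clause, the other half is still falsified only with polynomially small probability. They apply this at the first node of the protocol where the clause enters the closure of either player.

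We keep the uniform distribution and the two pseudorandom sides. However, a branching program chooses its queries adaptively. The split of the variables then has to depend on the whole computation, and there is no protocol tree in which to look for a first node. We therefore need a form of the observation that speaks about one rectangle at a time. The proof has four steps.

\begin{enumerate}
\item As in~\cite{BRS93,BJS01,Ajtai02,BSSV03}, we cut the computation into phases. Alice receives a few phases and Bob receives all the others. Alice's side $A$ consists of variables that Bob's phases do not query. The use of two groups of very different sizes goes back to Ajtai.

\item Bob's side $B$ is a \emph{random} set, somewhat larger than $A$, that Alice's phases avoid. Alice queries few variables, so avoiding $B$ costs her little entropy. Bob has to avoid $A$, which costs him about $\log\binom n{|A|}$ bits, and this is small compared with $|B|$. We obtain sides of size $n/k^{O(k)}$, where~\cite{BSSV03} has $n/k^{O(k^2)}$.

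\item We select Alice's phases by looking at a random sample of the variables. This choice preserves the product structure. Hence the uniform distribution is an \emph{exact} mixture of rectangles, up to an exponentially small part.

\item A uniform assignment falsifies $\nu=m2^{-\Delta}$ clauses on average. We show that on every rectangle with two dense sides the average is at least $\nu-o(1)$, even if any one clause is left out of the count. Leaving out the clause that the program outputs and averaging over the rectangles, we find that this clause is falsified with probability $o(1)$.
\end{enumerate}

Both sides are used in the last step. We sample $M$ points from each side and get a grid of $M^2$ assignments. Two assignments in the same row still differ on the other side, so a random clause almost never fails on both. The grid thus gives $M^2$ nearly uncorrelated tests but is described by $2Mn$ bits, which allows a union bound. This count resembles the proof that a random function is a two-source extractor~\cite{CG88}. Summing a fixed weight over the parts of a partition is familiar from the partition bound~\cite{JK10} and from pseudo-measure arguments~\cite{dREGR26}.

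The sides of our rectangles have unequal sizes. This is of no use for the quadratic forms of~\cite{Ajtai05,BSSV03}, because the long side may lie in the kernel of the associated bilinear form. For Theorem~\ref{thm:explicit} we take instead a sumset extractor of Chattopadhyay and Liao~\cite{CL22}, who have also used such extractors against read-once linear branching programs~\cite{CL23}.

\section{Notation and Tools}

Logarithms are binary, and random variables are written in bold. For $\bm y\in\Sigma^A$, let $\Hinf(\bm y)\coloneqq\min_y\log(1/\Pr[\bm y=y])$, and define the \emph{deficiency} $\Dinf(\bm y)\coloneqq|A|\log|\Sigma|-\Hinf(\bm y)$. The alphabet $\Sigma$ is $\ZO$ except in Lemma~\ref{lem:decomposition} and its application to Theorem~\ref{thm:ed}. A Hamming ball of radius $s/20$ in $\ZO^s$ has at most $2^{0.29s}$ points.

We use the following tail bound, proved in Appendix~\ref{app:tail} for completeness.

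\begin{lemma}[\cite{Maurer03}]\label{lem:tail}
Let $\bm Z_1,\dots,\bm Z_m\ge0$ be independent, with $\sum_i\Exp[\bm Z_i^2]\le V$. For all $s>0$,
\[
\Pr\Big[\sum_i\bm Z_i\le\sum_i\Exp[\bm Z_i]-s\Big]\le\exp(-s^2/(2V)).
\]
\end{lemma}

The next result is needed only for Theorem~\ref{thm:explicit}.

\begin{theorem}[\cite{CL22}]\label{thm:sumset}
There are a constant $C_0\ge1$ and a polynomial-time computable family $f_n\colon\ZO^n\to\ZO$ such that, for all large $n$ and all independent $\bm u,\bm v\in\ZO^n$ of min-entropy at least $\log^{C_0}n$, we have $|\Pr[f_n(\bm u\oplus\bm v)=1]-1/2|\le1/100$.
\end{theorem}

We treat all the restrictions on programs through one definition.

\begin{definition}[Phases]
Fix an integer $k$ and let $h\coloneqq\lfloor n/k^3\rfloor\ge1$. The \emph{phase from a node $v$} runs the program from $v$. It stops on reaching a sink, or a node whose variable would be the $(h+1)$-st distinct variable queried since $v$. A program is \emph{$k$-short} if, on every input, it gets from the source to a sink in at most $k^4$ consecutive phases.
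\end{definition}

The phase from $v$ is a decision tree that can be run on any input. It queries at most $h$ distinct variables and returns a node. The phase from a sink is empty.

\begin{fact}\label{fact:short}
Let $k\ge4$ and $n\ge4k^3$. Programs of time at most $kn/2$ are $k$-short. So are $(1,+\ell)$-programs with $\ell\le n/(3k^3)$.
\end{fact}

\begin{proof}
We have $h\ge3n/(4k^3)$, and every phase but the last queries exactly $h$ distinct variables. In the first case there are at most $kn/(2h)+1\le k^4$ phases. In the second case $\ell\le h/2$. Every phase but the last then contains at least $h/2$ variables that are queried just once in the whole computation, so there are at most $2n/h+1\le k^4$ phases.
\end{proof}

From now on $k_0$ is a sufficiently large absolute constant, and for an integer $k\ge k_0$ we write
\[
\gamma\coloneqq k^{-40k}.
\]

\section{Refuting CNFs in Few Phases}

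This section proves the following version of the main theorem.

\begin{theorem}\label{thm:short}
Let $k\ge k_0$, $\Delta\le n$ and $D\coloneqq2^{\gamma\Delta/200}$. Suppose that $2\le n\le D$ and $m\le D2^\Delta$. With probability at least $1-e^{-n}$ over $\bm\varphi\sim\mathfrak F(m,n,\Delta)$, every $k$-short program $P$ of size at most $2^{\gamma n}$ satisfies
\[
\Pr_{\bm x\sim\ZO^n}[C_{P(\bm x)}(\bm x)=0]\le4/D.
\]
\end{theorem}

The hypotheses imply $D\ge n\ge\Delta\ge1/\gamma$. Section~\ref{sec:derive} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:repeat}. Section~\ref{sec:dense} defines dense rectangles, and Section~\ref{sec:decomposition} decomposes a short program into them. Section~\ref{sec:lower} bounds the number of falsified clauses on a dense rectangle. The two parts are combined in Section~\ref{sec:proof}.

\subsection{Deriving Theorem~\ref{thm:main} from Theorem~\ref{thm:short}}\label{sec:derive}

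\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K\coloneqq\max(k_0,2k)$, and let $\gamma=K^{-40K}$ be the corresponding parameter. Choose $c$ so that $k^{ck}\ge400/\gamma$ for all $k\ge2$. Then $D\ge n^2$, so Theorem~\ref{thm:short} applies with $K$ in place of $k$. A program of time $kn$ is $K$-short by Fact~\ref{fact:short}, and $2^{n/k^{ck}}\le2^{\gamma n}$. Its success probability is therefore at most $4/D\le D^{-1/2}\le2^{-\Delta/k^{ck}}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:repeat}]
Take $k=k_0$, $C=200/\gamma$ and $\varepsilon=\gamma\le1/(3k_0^3)$. For large $n$, both kinds of programs are $k_0$-short by Fact~\ref{fact:short}. By Theorem~\ref{thm:short}, whp none of size at most $2^{\varepsilon n}$ is correct on all inputs.
\end{proof}

\subsection{Dense Rectangles}\label{sec:dense}

We view rectangles as distributions. They need not be uniform on their support.

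\begin{definition}[Dense rectangle]
A random variable $\bm x\in\Sigma^n$ is an \emph{$s$-dense rectangle} if there are disjoint sets $A,B\subseteq[n]$, each of size at least $s$, such that
\begin{itemize}[itemsep=0cm]
\item the coordinates of $\bm x$ outside $A\cup B$ are constant;
\item $\bm x_A$ and $\bm x_B$ are independent;
\item $\Dinf(\bm x_A)\le|A|/3$ and $\Dinf(\bm x_B)\le|B|/3$.
\end{itemize}
\end{definition}

\begin{definition}[Separated grid]
An \emph{$M$-grid} is a list $u_1,\dots,u_M,v_1,\dots,v_M\in\ZO^n$. Its \emph{points} are $w_{pq}\coloneqq u_p\oplus v_q$ for $p,q\in[M]$. It is \emph{$d$-separated} if $w_{pq}$ and $w_{p'q'}$ are at Hamming distance at least $d$ whenever $(p,q)\ne(p',q')$.
\end{definition}

\begin{lemma}\label{lem:sample}
For every $s$-dense rectangle $\bm x\in\ZO^n$ and every $M$, there is a random $M$-grid in which every point is distributed as $\bm x$, and which is $(s/20)$-separated with probability at least $1-M^22^{-s/3}$.
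\end{lemma}

\begin{proof}
Let the $\bm u_p$ be copies of $\bm x$ with the coordinates in $B$ set to zero. Let the $\bm v_q$ be copies of $\bm x$ with the coordinates outside $B$ set to zero. All $2M$ copies are independent. Since $\bm x_A$ and $\bm x_B$ are independent, each $\bm u_p\oplus\bm v_q$ is distributed as $\bm x$.

Two independent copies of $\bm x_A$ are within distance $|A|/20$ with probability at most $2^{0.29|A|}\cdot2^{-2|A|/3}\le2^{-s/3}$. The same holds for $B$. There are $2\binom M2\le M^2$ pairs to consider. If none of them is close, then the grid is separated, because $A$ and $B$ are disjoint.
\end{proof}

\subsection{Dense rectangles from branching programs}\label{sec:decomposition}

\begin{lemma}\label{lem:decomposition}
Let $k\ge k_0$ and $n\ge1/\gamma$. Let $P$ be a $k$-short program over $\Sigma^n$ of size at most $2^{\gamma n}$, and let $\bm x\sim\Sigma^n$ be uniform. There is a random variable $\bm R$, jointly distributed with $\bm x$, that takes a good value with probability at least $1-e^{-\gamma n}$. Here a value $\rho$ is \emph{good} if, conditioned on $\bm R=\rho$, the output $P(\bm x)$ is constant and $\bm x$ is a $\gamma n$-dense rectangle.
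\end{lemma}

\begin{proof}
We use the parameters
\[
r\coloneqq k^4,\qquad\lambda\coloneqq k^{-8k},\qquad t\coloneqq\lfloor\lambda^2n\rfloor,\qquad a\coloneqq\lfloor\lambda n/32\rfloor,\qquad b\coloneqq a\lceil40k\log k\rceil.
\]
Thus $\gamma=\lambda^5$. The following estimates are checked in Appendix~\ref{app:estimates}.

\begin{fact}\label{fact:estimates}
We have $a\ge\gamma n$, and
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0cm]
\item $r\gamma n+rt\le a/100$;
\item if $0\le q\le2kh+a$, then $q+b\le n/2$ and $\binom nb\le2^{a/100}\binom{n-q}b$;
\item $\binom na\le2^{b/4}$;
\item $(1+1/\lambda)e^{-\lambda t/16}+2\cdot2^{-a/5}\le e^{-\gamma n}$.
\end{enumerate}
\end{fact}

Pad every computation with empty phases so that it has exactly $r$ of them. On input $x$, let $v_0,\dots,v_r$ be the nodes at which the phases begin and end. Let $Q_j(x)$ be the set of variables queried in phase $j$. For $F\subseteq[r]$, let
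\[
U_F(x)\coloneqq[n]\setminus\bigcup_{j\notin F}Q_j(x).
\]
Given $x$, we sample $\bm R$ as follows.
\begin{enumerate}
\item Choose independent uniform \emph{probes} $z=(z_1,\dots,z_t)\in[n]^t$. The \emph{label} $\omega$ of $x$ consists of $v_1,\dots,v_r$ and of the $rt$ bits that say whether $z_i\in Q_j(x)$.
\item Among the sets $F\subseteq[r]$ of size $2k$, take the one that maximizes $|\{i:z_i\in U_F(x)\}|$, breaking ties lexicographically. This set is determined by $\omega$.
\item If $|U_F(x)|<a$, output $\bot$. Otherwise let $A=A(x)$ be the set of the $a$ smallest elements of $U_F(x)$.
\item Let $Q(x)\coloneqq\bigcup_{j\in F}Q_j(x)$. Choose a uniformly random $b$-element set $B\subseteq[n]\setminus(Q(x)\cup A)$.
\item Output $(z,\omega,A,B,\sigma)$, where $\sigma$ is the restriction of $x$ to $[n]\setminus(A\cup B)$.
\end{enumerate}
By Fact~\ref{fact:estimates}(i), there are at most $2^{a/100}$ labels. Since $|Q(x)\cup A|\le2kh+a$, part~(ii) shows that step~4 is possible, and that each admissible set $B$ is chosen with probability
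\begin{equation}\label{eq:weight}
\binom{n-|Q(x)\cup A|}{b}^{-1}\in\left[\binom nb^{-1},\ 2^{a/100}\binom nb^{-1}\right].
\end{equation}
The label contains the sink $v_r$, so every value of $\bm R$ other than $\bot$ determines $P(\bm x)$.

\begin{claim}\label{cl:probes}
For every $x$, the output is $\bot$ with probability at most $(1+1/\lambda)e^{-\lambda t/16}$.
\end{claim}

\begin{proof}
There are at most $r^{2k}=1/\lambda$ sets $F$ of size $2k$. Since $\sum_j|Q_j(x)|\le rh\le kn$, at least $n/2$ variables are queried in at most $2k$ phases. Each of them lies in some $U_F(x)$, so $|U_{F^*}(x)|\ge\lambda n/2$ for some $F^*$. By the Chernoff bound, $U_{F^*}(x)$ receives at least $\lambda t/4$ probes, except with probability $e^{-\lambda t/16}$.

If $|U_F(x)|<a$, then $U_F(x)$ receives at most $\lambda t/32$ probes in expectation. It receives $\lambda t/4$ or more with probability at most $(e/8)^{\lambda t/4}\le e^{-\lambda t/16}$. A union bound over $F$ finishes the proof.
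\end{proof}

Now fix a value $\rho=(z,\omega,A,B,\sigma)$ of positive probability. Let $T_j$ be the phase from the node $v_{j-1}$ named in $\omega$, where $v_0$ is the source. We say that $T_j$ \emph{confirms} $\omega$ on an input if it returns $v_j$ and queries exactly the probes that $\omega$ prescribes. By induction on $j$, an input has label $\omega$ if and only if all of $T_1,\dots,T_r$ confirm $\omega$ on it. We define two sets.
\begin{itemize}
\item $X_\rho$ consists of those $\alpha\in\Sigma^A$ for which every $T_j$ with $j\in F$, run on the partial input $(\sigma,\alpha)$, makes no query in $B$ and confirms $\omega$.
\item $Y_\rho$ consists of those $\beta\in\Sigma^B$ for which every $T_j$ with $j\notin F$, run on the partial input $(\sigma,\beta)$, makes no query in $A$ and confirms $\omega$, and for which $A$ is the set of the $a$ smallest variables that none of these trees queries.
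\end{itemize}

\begin{claim}\label{cl:product}
Conditioned on $\bm R=\rho$, the variables $\bm x_A$ and $\bm x_B$ are independent, $\bm x_B$ is uniform on $Y_\rho$, and $\bm x_A$ takes each value with probability at most $2^{a/100}/|X_\rho|$.
\end{claim}

\begin{proof}
Let $x=(\sigma,\alpha,\beta)$. Suppose that the procedure can output $\rho$ on $x$. Then all trees confirm $\omega$. By step~4 the trees in $F$ avoid $B$. By step~3 the other trees avoid $A$, and $A$ is the set of their $a$ smallest unqueried variables. Hence $\alpha\in X_\rho$ and $\beta\in Y_\rho$.

Conversely, let $\alpha\in X_\rho$ and $\beta\in Y_\rho$. Each tree runs on $x$ as it does on its partial input. So $x$ has label $\omega$, step~3 produces $A$, and $B$ is admissible in step~4. In this case
\[
\Pr[\bm R=\rho\mid\bm x=x]=n^{-t}\binom{n-|Q(x)\cup A|}b^{-1}.
\]
The set $Q(x)$ is determined by $(\sigma,\alpha)$. Thus the conditional probability of $x$ is proportional to a function of $\alpha$ supported on $X_\rho$, times the indicator of $\beta\in Y_\rho$. By~\eqref{eq:weight}, the first function varies over $X_\rho$ by a factor of at most $2^{a/100}$.
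\end{proof}

It remains to see that both sets are usually large. Call $X_\rho$ \emph{small} if $|X_\rho|<2^{-a/4}|\Sigma|^a$, and call $Y_\rho$ \emph{small} if $|Y_\rho|<2^{-b/3}|\Sigma|^b$.

\begin{claim}\label{cl:large}
Each of the events ``$\bm R\ne\bot$ and $X_{\bm R}$ is small'' and ``$\bm R\ne\bot$ and $Y_{\bm R}$ is small'' has probability at most $2^{-a/5}$.
\end{claim}

\begin{proof}
Fix $z$, a $b$-element set $B$, and a label $\omega$. This fixes $F$ and the trees $T_j$. Let $G$ be the set of inputs $x$ that have label $\omega$, pass step~3, and make $B$ admissible in step~4. Each $x\in G$ determines a value $\rho(x)=(z,\omega,A(x),B,\sigma)$.

Suppose that, for every choice of $(z,B,\omega)$, the inputs $x\in G$ for which $\rho(x)$ has some property form at most a $\mu$ fraction of $\Sigma^n$. Sum over the $n^t$ choices of $z$, the $\binom nb$ choices of $B$ and the at most $2^{a/100}$ labels. By~\eqref{eq:weight}, $\bm R$ has that property with probability at most $2^{a/50}\mu$.

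\emph{The set $X$.} For $x\in G$, let the \emph{cell} of $x$ be the subcube of inputs that agree with $x$ outside $A(x)$. The trees $T_j$ with $j\notin F$ behave in the same way on the whole cell, and their queries determine $A(x)$. Hence any two cells are equal or disjoint. All members of $G$ in the cell of $x$ have the same value $\rho(x)$, and they are exactly the inputs $(\sigma,\alpha,x_B)$ with $\alpha\in X_{\rho(x)}$. If this set is small, they fill less than a $2^{-a/4}$ fraction of the cell. So we may take $\mu=2^{-a/4}$, and $2^{a/50}\mu\le2^{-a/5}$.

\emph{The set $Y$.} Fix also an $a$-element set $A$, and consider a subcube obtained by fixing all coordinates outside $B$. The members $x$ of $G$ in this subcube with $A(x)=A$ share one value $\rho$, and they satisfy $x_B\in Y_\rho$. If $Y_\rho$ is small, they fill less than a $2^{-b/3}$ fraction of the subcube. Summing over $A$ and using Fact~\ref{fact:estimates}(iii), we may take $\mu=\binom na2^{-b/3}\le2^{-b/12}$. Since $b\ge40a$, again $2^{a/50}\mu\le2^{-a/5}$.
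\end{proof}

Let $\rho\ne\bot$ be such that neither set is small. Conditioned on $\bm R=\rho$, Claim~\ref{cl:product} gives $\Dinf(\bm x_A)\le a/4+a/100\le a/3$ and $\Dinf(\bm x_B)\le b/3$. As $b\ge a\ge\gamma n$, the value $\rho$ is good. By Claims~\ref{cl:probes} and~\ref{cl:large} and Fact~\ref{fact:estimates}(iv), all other values together have probability at most $e^{-\gamma n}$.
\end{proof}

\subsection{Lower bound against dense rectangles}\label{sec:lower}

In this subsection the parameters are those of Theorem~\ref{thm:short}. Let $\nu\coloneqq m2^{-\Delta}\le D$. Write $N(x)$ for the number of clauses of $\varphi$ falsified by $x$, and $N_{-i}(x)$ for the same count with $C_i$ left out.

\begin{lemma}\label{lem:count}
With probability at least $1-e^{-n}$ over $\bm\varphi\sim\mathfrak F(m,n,\Delta)$, every $\gamma n$-dense rectangle $\bm x\in\ZO^n$ and every $i\in[m]$ satisfy
\[
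\Exp_{\bm x}[N_{-i}(\bm x)]\ge\nu-3/D.
\]
\end{lemma}

\begin{proof}
Let $\delta\coloneqq\gamma/20$ and $M\coloneqq\lceil16D^4\rceil$. Since $D\ge17$, we have $M\le D^5$, and so
\begin{equation}\label{eq:M}
M^2\le D^{10}=2^{\delta\Delta}.
\end{equation}
There are too many rectangles for a union bound, so we first treat grids.

\begin{claim}\label{cl:grid}
With probability at least $1-e^{-n}$ over $\bm\varphi$, every $\delta n$-separated $M$-grid and every $i\in[m]$ satisfy
\[
\frac1{M^2}\sum_{p,q}N_{-i}(w_{pq})\ge\nu-2/D.
\]
\end{claim}

\begin{proof}
Fix the grid and $i$. Let $\bm Z_j$ be the fraction of the grid's points that falsify the $j$-th clause. These variables are independent and nonnegative, with mean $2^{-\Delta}$.

Two points can falsify the same clause only if the clause avoids every coordinate where they differ. For two distinct points of the grid, a random clause is therefore falsified by both with probability at most $2^{-\Delta}(1-\delta)^\Delta$. By~\eqref{eq:M}, $(1-\delta)^\Delta\le2^{-\delta\Delta}\le M^{-2}$. Adding the contribution of equal points gives
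\[
\Exp[\bm Z_j^2]\le2^{-\Delta}\left(M^{-2}+(1-\delta)^\Delta\right)\le2\cdot2^{-\Delta}M^{-2}.
\]
Hence $\sum_{j\ne i}\Exp[\bm Z_j^2]\le2D/M^2$, while $\sum_{j\ne i}\Exp[\bm Z_j]=\nu-2^{-\Delta}\ge\nu-1/D$. Lemma~\ref{lem:tail} with $s=1/D$ yields
\[
\Pr\Big[\sum_{j\ne i}\bm Z_j<\nu-2/D\Big]\le\exp\left(-\frac{M^2}{4D^3}\right)\le e^{-4MD}.
\]
The number of grids is at most $2^{2Mn}\le e^{2MD}$, and the number of indices is $m\le D2^n\le e^{2D}$. The total failure probability is at most $e^{2D-2MD}\le e^{-n}$.
\end{proof}

Fix a formula for which the conclusion of the claim holds. Given a $\gamma n$-dense rectangle $\bm x$, sample a grid by Lemma~\ref{lem:sample}. By~\eqref{eq:M} and $\Delta\le n$, the grid fails to be $\delta n$-separated with probability at most
\[
M^22^{-\gamma n/3}\le2^{\gamma n/20-\gamma n/3}\le2^{-\gamma n/4}\le D^{-2}.
\]
Every point of the grid is distributed as $\bm x$, and $N_{-i}\ge0$. Therefore
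\[
\Exp[N_{-i}(\bm x)]=\Exp\Big[\frac1{M^2}\sum_{p,q}N_{-i}(\bm w_{pq})\Big]\ge\nu-\frac2D-\frac\nu{D^2}\ge\nu-\frac3D.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:short}}\label{sec:proof}

\begin{proof}
Fix a formula for which the conclusion of Lemma~\ref{lem:count} holds. Let $P$ be a $k$-short program of size at most $2^{\gamma n}$, and let $\bm x$ be uniform. Every clause is falsified with probability exactly $2^{-\Delta}$, so
\begin{equation}\label{eq:mean}
\nu=\Exp[N(\bm x)]=\Pr[C_{P(\bm x)}(\bm x)=0]+\Exp[N_{-P(\bm x)}(\bm x)].
\end{equation}
Take $\bm R$ from Lemma~\ref{lem:decomposition}. Conditioned on a good value of $\bm R$, the index $P(\bm x)$ is constant and $\bm x$ is a $\gamma n$-dense rectangle. So the conditional expectation of $N_{-P(\bm x)}(\bm x)$ is at least $\nu-3/D$. For the other values of $\bm R$ it is nonnegative. Since $\nu\le D$ and $e^{-\gamma n}\le D^{-2}$, we get
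\[
\Exp[N_{-P(\bm x)}(\bm x)]\ge\nu-3/D-\nu e^{-\gamma n}\ge\nu-4/D.
\]
Together with~\eqref{eq:mean}, this proves the theorem.
\end{proof}

\section{Trade-offs for Explicit Functions}

Both remaining theorems follow from Lemma~\ref{lem:decomposition}. For $S'\ge1$ with $n/S'$ large enough, let $k(S')$ be the largest integer $k$ with $k^{40k}\le n/S'$. Then
\[
k(S')\ge k_0\qquad\text{and}\qquad k(S')=\Omega\left(\frac{\log(n/S')}{\log\log(n/S')}\right).
\]
For $k=k(S')$ we have $\gamma n\ge S'\ge1$. By Fact~\ref{fact:short}, Lemma~\ref{lem:decomposition} then applies to every program of space at most $S'$ and time at most $kn/2$.

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Let $f_n$ be the function from Theorem~\ref{thm:sumset}. Put $S'\coloneqq\max(S,2\log^{C_0}n)$, so that $\log(n/S')=\Omega(\log(n/S))$. Let $k\coloneqq k(S')$, and suppose that $T\le kn/2$.

Condition on a good value of $\bm R$. The output of the program is now constant. As in the proof of Lemma~\ref{lem:sample}, $\bm x$ is the XOR of two independent strings, and each has min-entropy at least $2\gamma n/3\ge\log^{C_0}n$. So the output equals $f_n(\bm x)$ with conditional probability at most $0.51$. Overall the program is correct with probability at most $0.51+e^{-\gamma n}<2/3$, a contradiction.
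\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ed}]
Let $\Sigma=[n^2]$ and $k\coloneqq k(S)$, and suppose that $T\le kn/2$. A uniform input has distinct entries with probability at least $1/2$, and $\bm R$ is good with probability at least $1-1/e$. So there is a good value $\rho$ on which the program answers ``distinct''. Condition on $\bm R=\rho$.

The support of $\bm x_A$ has at least $(2^{-1/3}|\Sigma|)^{|A|}$ elements. Hence at least $2^{-1/3}|\Sigma|>|\Sigma|/2$ symbols occur in these strings. The same is true of $\bm x_B$, so some symbol occurs on both sides. By independence, some input in the support has a repeated entry, and the program is wrong on it.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:tail}}\label{app:tail}

For $y\ge0$ we have $e^{-y}\le1-y+y^2/2$. So for every $\theta>0$,
\[
\Exp[e^{-\theta\bm Z_i}]\le\exp\left(-\theta\Exp[\bm Z_i]+\theta^2\Exp[\bm Z_i^2]/2\right).
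\]
By independence and Markov's inequality, the probability in the lemma is at most $\exp(-\theta s+\theta^2V/2)$. Take $\theta=s/V$.\qed

\section{Proof of Fact~\ref{fact:estimates}}\label{app:estimates}

Recall that $k\ge k_0$ is large, $\lambda=k^{-8k}$, $\gamma=\lambda^5$ and $n\ge\lambda^{-5}$. Hence
\[
\lambda n/64\le a\le\lambda n/32,\qquad\lambda^2n/2\le t\le\lambda^2n,\qquad40ak\log k\le b\le41ak\log k.
\]
In particular, $a\ge\gamma n$.

\paragraph{Part (i).} We have $r\gamma n+rt\le2k^4\lambda^2n\le\lambda n/6400\le a/100$.

\paragraph{Part (ii).} Here $q\le2n/k^2+a\le3n/k^2$ and $b\le2k\lambda n\log k$, so $q+b\le n/2$. Then
\[
\binom nb\Big/\binom{n-q}b=\prod_{i=0}^{b-1}\left(1+\frac q{n-q-i}\right)\le\left(1+\frac6{k^2}\right)^b\le2^{9b/k^2}.
\]
The exponent is at most $369a(\log k)/k\le a/100$.

\paragraph{Part (iii).} We have $\log\binom na\le a\log(en/a)\le a\log(64e/\lambda)\le9ak\log k\le b/4$.

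\paragraph{Part (iv).} Both $e^{-\lambda t/16}$ and $2^{-a/5}$ are at most $e^{-\lambda^3n/32}$. So the left-hand side is at most $(4/\lambda)e^{-\lambda^3n/32}$. Since $\lambda^3n\ge\lambda^{-2}$, we have $4/\lambda\le e^{\lambda^3n/64}$. Finally, $e^{-\lambda^3n/64}\le e^{-\lambda^5n}=e^{-\gamma n}$.\qed

\end{document}
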